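\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\OPT}{\textnormal{\textsc{Opt}}}
\newcommand{\ALG}{\textnormal{\textsc{Alg}}}
\newcommand{\PB}{\textnormal{\textsc{PB}}}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\qv}[1]{\langle #1\rangle}
\DeclareMathOperator{\move}{move}
\DeclareMathOperator{\delay}{delay}
\DeclareMathOperator{\pen}{pen}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\pa}{parent}
\renewcommand{\O}{\mathcal O}

\title{From weighted paging with delay to $k$-server with delay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
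We extend the tight $\O(\log k)$ bound for randomized weighted paging with delay, due to Born, Disser, and Thelen and to Naor and Tsachor, from weighted stars to $k$-server with delay on all weighted trees of constant depth. Against an optimum with $h\le k$ servers, our ratio improves to $\O(\log\frac{2k}{k-h+1})$, which is tight for all $h$ and $k$. On arbitrary $n$-point metrics we obtain the ratio $\O(\log k\log n)$, which is tight for $k=n^{\Omega(1)}$. The previous bounds were $\O(k\operatorname{polylog}n)$ for delay, and polylogarithmic in $n$ and the aspect ratio for deadlines. Our algorithms follow the posterior distribution of the offline optimum, as in recent work on $k$-server without delay. The main new idea is to price preemptive service by this posterior as well. The proofs use the minimax theorem and do not give efficient algorithms.
\end{abstract}

\section{Introduction}

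In \emph{$k$-server with delay}, also called online service with delay \cite{AGGP}, requests appear over time at the points of a metric space. A request generates delay cost until one of $k$ servers visits it, and an algorithm pays this cost plus the distance traveled. On a weighted star, this is \emph{weighted paging with delay}: leaves are pages and servers are cache slots.

Born, Disser, and Thelen \cite{BDT} and, independently, Naor and Tsachor \cite{NT} recently proved that the randomized competitive ratio on weighted stars is $\Theta(\log k)$. Much less is known beyond stars. For general delay functions, the bounds of Azar et al.\ \cite{AGGP} are linear in $k$, already on hierarchically separated trees (HSTs) of constant depth. A polylogarithmic ratio is known for deadlines, but it depends on the aspect ratio of the metric \cite{GKP2}. Born et al.\ name HSTs as a natural next target.

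We show that the logarithmic bound holds on every weighted tree of constant depth, and that one more factor of $\log n$ suffices on every metric space. We state the results below and describe the ideas in Section~\ref{sec:technique}.

\subsection{Our results}

All algorithms are clairvoyant, as in \cite{BDT}. In asymptotic bounds, $\log k$ stands for $\log(k+1)$. The depth of a rooted tree is the largest number of edges on a path from the root.

\begin{theorem}\label{thm:tree}
Let $1\le h\le k$. On every tree of depth $D$ with arbitrary edge lengths, $k$-server with delay has a randomized online algorithm that is $\O\big(D^4\log\frac{2k}{k-h+1}\big)$-competitive against an optimum with $h$ servers.
\end{theorem}

The main theorem of \cite{BDT} is the case $D=1$, $h=k$. For constant $D$, Theorem~\ref{thm:tree} matches the lower bounds for classical paging \cite{Fiat,Young}. To our knowledge, the dependence on $h$ is new even for $D=1$. For example, weighted paging with delay has a constant competitive ratio once the online cache is larger by any fixed factor.

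\begin{theorem}\label{thm:metric}
On every $n$-point metric space, $k$-server with delay has an $\O(\log k\log n)$-competitive randomized online algorithm. On ultrametrics, and hence on HSTs of any depth, it has an $\O(\log n)$-competitive one.
\end{theorem}

\paragraph{Significance}
Even without delay, some metrics on $k+1$ points force the ratio $\Omega(\log^2k)$ \cite{BCR}, and the uniform metric forces $\Omega(\log k)$ \cite{Fiat}. So both bounds of Theorem~\ref{thm:metric} are tight in the worst case when $n^{\Omega(1)}\le k<n$. As a function of $n$, the competitive ratio of $k$-server with delay is therefore $\Theta(\log^2n)$ in general and $\Theta(\log n)$ on HSTs, the same as without delay. Both theorems also hold for deadlines (Remark~\ref{rem:deadlines}).

\paragraph{Limitations}
The algorithm of \cite{BDT} is explicit, whereas our theorems assert existence. We have not optimized the exponent of $D$. It remains open whether general metrics admit a ratio that depends only on $k$.

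\subsection{Technique}\label{sec:technique}

\paragraph{Following the posterior.}
By the minimax theorem, we may assume that the input is drawn from a known distribution. We embed the metric into an HST and compute, for every node $v$, the conditional probability $z_v$ that the optimum has no server below $v$. The tree allocation of \cite{OAI} yields a \emph{base trajectory} of $k$ servers that leaves each subtree empty with probability $\O(z_v)$ and moves $\O(\log k)$ times as much as the optimum. We serve requests by round trips from this trajectory.

\paragraph{Pricing preemptive service.}
Choosing the round trips is an aggregation problem, on which the usual methods lose a factor $\log n$. For a tight bound, this loss must be added to the losses of the base trajectory and the embedding, not multiplied by them. We group requests into batches, and a batch of level $j$ spends a budget of $2^j$ to cover its delay for as long as possible. A long tree edge $v$ is priced at roughly $z_v$ times its length. Short connections are priced in the original metric. Thus the plan is independent of the random choices of the base trajectory, and we can compare it directly with the optimum.

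\paragraph{Falling prices.}
This comparison fails if the probabilities $z_v$ fall after the budget is spent, and one fall can affect many levels at once. We use that the posterior is a martingale apart from the moves of the optimum. Since budgets grow geometrically, the price fluctuations of different levels are almost orthogonal, and a single entropy bound pays for all levels together.

\paragraph{Trees of small depth.}
To avoid the term $\log n$, we choose the round trips differently. Requests pass through one buffer per heavy path. While a buffer withholds new requests, everything below it is predictable and can be served in advance.

\subsection{Related work}

Azar et al.\ \cite{AGGP} introduced the problem and preemptive service. They obtained the ratios $\O(kD^4)$ on HSTs of depth $D$ and $\O(k\log^5n)$ in general. For $k=1$, Touitou \cite{T} gave a deterministic $\O(\log n)$-competitive algorithm. Gupta, Kumar, and Panigrahi obtained $\O(\log k\log n)$ on weighted stars \cite{GKP1}, and $\operatorname{polylog}(n\Delta)$ for deadlines on metrics of aspect ratio $\Delta$ \cite{GKP2}. The separation into a trajectory and additional visits is implicit in \cite{GKP1} and explicit in \cite{NT}. Our request levels and prize-collecting lookahead adapt the framework of Azar and Touitou \cite{AT,T}.

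Without delay, the optimal order for weighted paging, including $h<k$, is due to Bansal, Buchbinder, and Naor \cite{BBN}. Following \cite{BBMN,BCLLM}, a preprint of OpenAI \cite{OAI} gives the ratio $\O(\log^2k)$ on all metrics. It combines minimax with the posterior of the optimum, an approach also developed by Kesselheim et al.\ \cite{KMPS}. The $\O(\log k)$ base trajectory is essentially the allocation theorem of \cite{OAI}, and we do not claim it as new. We need a different statement and a variant for $h<k$, so Appendix~\ref{app:base} gives a full proof along the same lines. Our contribution is the treatment of delay in Sections~\ref{sec:alg}--\ref{sec:light}.

\section{Problem definition}\label{sec:problem}

Let $M$ be a metric space on $n\ge2$ points. An input is a finite sequence of requests $r=(p_r,a_r,d_r)$ with a location $p_r\in M$, an arrival time $a_r\ge0$, and a continuous, nondecreasing, unbounded function $d_r$ with $d_r(0)=0$. The whole request is revealed at time $a_r$. Servers start at fixed points and move instantaneously. If $t\ge a_r$ is the first time at which a server is at $p_r$, the request costs $\delay_r(t)=d_r(t-a_r)$. The optimum has $h\le k$ servers, where $h=k$ unless stated otherwise. An algorithm is $\rho$-competitive if $\E[\ALG]\le\rho\cdot\OPT+c$ on every input, with $c$ independent of the input.

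\paragraph{Trees.}
An \emph{HST over $M$} is a rooted tree $T$ whose leaves are the points of $M$ and all have the same depth. Edges of equal depth have equal length, and lengths grow by a factor $\tau$ per step towards the root. Here $\tau\ge4$ is an absolute constant fixed in Appendix~\ref{app:base}. We require distances in $T$ to be at least those in $M$.

We write $T_v$ for the subtree of $v$, and call the edge from $v$ to its parent \emph{edge $v$}. Its length is $w_v$. The distance $\hgt(v)$ from $v$ to its leaves satisfies $\hgt(\pa(v))\le2w_v$. Every node is its own ancestor. The tree has \emph{light depth} $D\ge1$ if we can pick one \emph{heavy} child of each internal node so that every root-leaf path has at most $D$ edges to other children, called \emph{light} edges.

Our servers may use the edges of $T$ as well as move within $M$. A real server follows such a server at no greater cost by staying at the last leaf it visited. A configuration \emph{covers} $v$ if it has a server in $T_v$, and \emph{misses} $v$ otherwise. For a trajectory $A$, let $\move_T(A)$ be its movement measured in $T$.

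\paragraph{Known input distributions.}
The following standard reduction is proved in Appendix~\ref{app:minimax}.

\begin{lemma}\label{lem:minimax}
Let $\rho,c\ge0$. If every finitely supported input distribution has an online algorithm with $\E[\ALG]\le\rho\,\E[\OPT]+c$, then there is a $\rho$-competitive randomized algorithm.
\end{lemma}

From now on, fix such a distribution and an HST $T$ over $M$. For each input, fix an optimal schedule $O$ that moves only at arrival times. This is possible because any move can be advanced to the preceding arrival. Let $O_t$ be its configuration after the moves at time $t$, and let $m_v$ be the expected number of its moves whose tree path uses edge $v$. Define
\[
\OPT_T=\sum_vw_vm_v+\E[\delay(O)],\qquad
z_v(t)=\Pr[\,O_t\text{ misses }v\mid\text{input up to time }t\,].
\]
We write $X\lesssim Y$ if $X\le CY+c$, where $C$ is absolute and $c$ depends only on $M,T,k,h$, and not on the distribution. Finally, let
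\[
\delta=\frac{k-h+1}{54k},\qquad L=\log\frac1\delta,\qquad
\zeta(z)=\big(\sqrt z-\sqrt\delta\,\big)_+^2 .
\]
The function $\zeta$ is convex, vanishes on $[0,\delta]$, and satisfies
\begin{equation}\label{eq:zeta}
\zeta(z)\le z,\qquad 0\le\zeta'(z)\le1,\qquad z\,\zeta'(z)^2=\zeta(z).
\end{equation}

\begin{proposition}[base trajectory; proof in Appendices~\ref{app:base} and~\ref{app:round}]\label{prop:base}
Let $\Lambda=\log(4k)$, or let $\Lambda=DL$ where $T$ has light depth $D$. There is a randomized online trajectory $A$ of $k$ servers on the nodes of $T$, moving at finitely many times, such that $\E[\move_T(A)]\lesssim\Lambda\cdot\OPT_T$ and, for every input in the support and all $v,t$,
\[
\Pr[A_t\text{ misses }v]\le36\,\zeta(z_v(t)).
\]
\end{proposition}

\section{Algorithm definition}\label{sec:alg}

We now define the algorithm \PB{} (\emph{Posterior Batching}) for Theorem~\ref{thm:metric}. Until the end of Section~\ref{sec:charging} we have $h=k$, so $\delta=1/(54k)$.

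\paragraph{Clusters.}
For a \emph{level} $j\in\mathbb Z$, let $\omega_j=2^j/(16k)$. The \emph{$j$-clusters} are the highest nodes $x$ with $\hgt(x)\le\omega_j$. Their subtrees partition $M$. Let $U_j$ be the set of non-root ancestors of $j$-clusters. The parent of any $v\in U_j$ has height above $\omega_j$, so
\begin{equation}\label{eq:long}
\omega_j<2w_v\quad\text{and}\quad 2^{j-1}<16k\,w_v\qquad\text{for all }v\in U_j.
\end{equation}

\paragraph{Planning a batch.}
A \emph{batch} $B$ is a set of requests with a level $j$ and a creation time $t$. For $t'\ge t$ and $r\in B$, let $\Delta_r=\delay_r(t')-\delay_r(t)$, whether or not $r$ has been served. For each $j$-cluster $x$, let $B_x$ be the requests of $B$ located in $T_x$, and put
\[
\pi_x=\min_W\Big(\operatorname{length}(W)+\sum_{r\in B_x:\,p_r\notin W}\Delta_r\Big),
\qquad \ell_x=\sum_{r\in B_x}\Delta_r .
\]
The minimum is over closed walks from $x$, which may use both $T$ and $M$. Let $W_x$ attain it. For the other nodes $v\in U_j$, let $\ell_v=\sum_{u\text{ child of }v}(\ell_u-w_u)_+$. The \emph{claim} of $v\in U_j$ is $c_v=\min\{\ell_v,w_v\}$, and $v$ is \emph{marked} if $c_v=w_v$. Thus delay flows towards the root, and each edge absorbs as much as its length allows. The root is unmarked. The \emph{price} of $t'$ is
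\begin{equation}\label{eq:price}
\sum_x\pi_x+\sum_{v\in U_j}c_v\,\zeta(z_v(t)).
\end{equation}
It is continuous in $t'$ and zero at $t'=t$. The \emph{horizon} of $B$ is the first $t'$ with price $2^j$. If there is none, $B$ is \emph{final}. In that case we take $t'$ so large that each $W_x$ visits all of $B_x$ and every node of $U_j$ above a request of $B$ is marked. From now on, $\Delta_r,\pi_x,W_x,c_v$ refer to the chosen $t'$.

\paragraph{Serving a batch.}
A cluster is \emph{reached} if all of its ancestors that $A_t$ misses are marked. When $B$ is created, \PB{} travels to all reached clusters $x$, follows their walks $W_x$, and returns to $A_t$. A final batch is then discarded. Any other batch becomes \emph{live}.

\paragraph{The algorithm.}
At each time $t$, \PB{} performs the following steps.
\begin{enumerate}
\item Move to $A_t$.
\item If $t$ is the horizon of some live batches, take the oldest among those of largest level $j$. This batch \emph{expires}. Remove all live batches of level at most $j$, and create one batch of level $j+1$ from their requests.
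\item For each request arriving now, create a batch containing only this request. The batch has level $-i$ if this is the $i$-th request of the input.
\end{enumerate}
The batches depend only on the input so far, and not on the random choices of $A$.

\subsection{Feasibility of \PB}

Suppose that a batch $B$ of level $j$ expires at time $t$. Let $I_B=[t^-,t]$, where $t^-$ is the previous time at which a batch of level $j$ expired, or $0$ if there is none. Let $\Delta(B)$ be the sum of $\Delta_r$ over the $r\in B$ that $O$ has not served by time $t$.

\begin{lemma}\label{lem:feasible}
\begin{enumerate}[label=(\alph*)]
\item Finitely many batches are created, and every request is served.
\item All requests of an expired batch $B$ arrive during $I_B$. For each level, every time lies in at most two of the intervals $I_B$.
\item $\sum_{B\text{ expired}}\Delta(B)\le\delay(O)$.
\end{enumerate}
\end{lemma}
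\begin{proof}
Every expiry raises the level of some request. Prices are at most $3\sum_vw_v$, so batches of large level are final. Hence every request eventually lies in a final batch, and is served when that batch is created. This gives (a).

A request that arrived before $t^-$ is afterwards either discarded or in a batch of level above $j$. Horizons are strictly later than creation times, so expiries at one level occur at distinct times. This gives (b).

For (c), the expired batches containing a request $r$ have non-overlapping lifetimes, and $\Delta_r$ is the increase of $\delay_r$ during the lifetime.
\end{proof}

\section{Reducing to expired batches}\label{sec:reducing}

We show that the price of a batch covers its expected movement and delay. It then suffices to bound the budgets of the batches that expire. Write $j(B)$ for the level of $B$.

\begin{proposition}\label{prop:cost}
$\E[\PB]\lesssim\E[\move_T(A)]+\E\sum_{B\text{ expired}}2^{j(B)}$.
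\end{proposition}
\begin{proof}
Fix the input and a batch $B$ of level $j$ created at time $t$. Abbreviate $\zeta_v=\zeta(z_v(t))$.

We first bound the movement. A covered cluster $x$ with a nontrivial walk costs at most $2\hgt(x)+\operatorname{length}(W_x)\le2\operatorname{length}(W_x)$. Group the other reached clusters by their highest missed ancestor $v$. Since $\pa(v)$ is covered, some server is within distance $2w_v$ of it. This server serves the group by traversing only missed marked edges, each twice, and the walks $W_x$. By Proposition~\ref{prop:base}, the expected movement is at most
\[
2\sum_x\operatorname{length}(W_x)+6\sum_{v\text{ marked}}36\,\zeta_vw_v=\O(2^j).
\]

Next we bound the delay paid while $B$ is live. Requests that the walk of their cluster does not visit contribute at most $\sum_x\pi_x$. Any other request $r$ is served at time $t$ unless $A_t$ misses the lowest unmarked ancestor $v(r)$ of its cluster. It therefore contributes at most $36\,\zeta_{v(r)}\Delta_r$ in expectation, which is zero if $v(r)$ is the root.

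Consider an unmarked $v\in U_j$. No flow passes an unmarked edge, so $\sum_{r:v(r)=v}\Delta_r$ equals the sum of the claims $c_u$ of the nodes whose lowest unmarked ancestor is $v$. These nodes lie in $T_v$ and so satisfy $\zeta_u\ge\zeta_v$. Hence $\sum_r\zeta_{v(r)}\Delta_r\le\sum_u\zeta_uc_u\le2^j$.

Thus $B$ costs $\O(2^j)$ in expectation. The batches from step 3 cost $\O(\sum_i2^{-i})=\O(1)$ in total. Every other batch is created by an expiry one level below.
\end{proof}

Let $b_j=2^{j-1}$. A batch of level $j$ is \emph{local} if $\sum_x\pi_x\ge b_j$, and \emph{global} otherwise. Its \emph{current value} is $Z_B=\sum_{v\in U_j}c_v\zeta(z_v)$, with the claims fixed and $z$ evaluated at the current time. A live global batch starts with $Z_B\ge b_j$. For every $Z_B\ge0$,
\begin{equation}\label{eq:split}
b_j\le\frac{(b_j-Z_B)_+^2}{b_j}+2\min\{b_j,Z_B\}.
\end{equation}
We apply this when a global batch expires, and call the first term its \emph{shortfall}. Section~\ref{sec:potential} bounds the shortfalls. Section~\ref{sec:charging} bounds the second term and the local batches.

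\section{The shortfall potential}\label{sec:potential}

\paragraph{A continuous posterior.}
The posterior changes only at the finitely many arrival times in the support. At each such time we insert two stages of auxiliary time.

In the first stage, we encode the new observation injectively as a number $\xi$. We reveal the process $\xi s+\mathrm{BM}_s$, $s\ge0$, where $\mathrm{BM}$ is an independent Brownian motion, and compress its time axis to a unit interval. By Bayes' formula, the conditional law of the optimum's old configuration is then a continuous martingale, and it ends at the law given the observation. In the second stage, we interpolate linearly to the conditional law of the new configuration. An online algorithm can simulate both stages, and $z(t)$ is unchanged at real times.

Every posterior probability is now a continuous semimartingale. For such a process $Y$, let $\qv Y$ be its quadratic variation, let $\partial Y$ be the differential of its finite-variation part, and let $\|Y\|=\E\int|\partial Y|$. Only second stages contribute to $\partial z_v$, so $\|z_v\|\le m_v$. For any $[0,1]$-valued continuous semimartingale $a$, It\^o's formula for $a^2$ and for $(a+\delta)\log(a+\delta)$ gives
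\begin{equation}\label{eq:ito}
\E\int\dd\qv a\lesssim\|a\|,\qquad
\E\int\frac{\dd\qv a}{a+\delta}\lesssim L\|a\|.
\end{equation}

\begin{lemma}\label{lem:shortfall}
The expected total shortfall of expired global batches is $\lesssim\log k\cdot\OPT_T$.
\end{lemma}
\begin{proof}
The \emph{leader} of level $j$ is its live batch with the earliest horizon, preferring older batches. Only leaders expire. The batches of a level are removed all at once, so a batch can become leader only at its creation.

If the leader $B$ is global, let $Z_j=Z_B$, let $c^j_v$ be its claims (zero outside $U_j$), and let $\Phi_j=(b_j-Z_j)_+^2/b_j$. Otherwise let $\Phi_j=0$. The potential $\Phi_j$ is nonnegative, starts at zero, and drops to zero whenever the leader changes. So the total shortfall is at most the net change of $\sum_j\Phi_j$ during auxiliary time, when the batches are fixed.

Call $j$ \emph{active} if $\Phi_j>0$, which means $Z_j<b_j$. Apply It\^o's formula, which is valid because all functions involved have Lipschitz derivatives. The second-order term of $\zeta$ increases $Z_j$, so it only decreases $\Phi_j$. The martingale terms have mean zero. Hence the expected shortfall is at most
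\begin{equation}\label{eq:twoterms}
\E\int\sum_{j\text{ active}}\Big(2\sum_vc_v^j\,\zeta'(z_v)\,|\partial z_v|+\frac{\dd\qv{Z_j}}{b_j}\Big).
\end{equation}
Only nodes with $z_v>\delta$ contribute, and we restrict attention to them.

For the first term, an active level has $c^j_v\zeta(z_v)\le b_j$. By \eqref{eq:zeta},
\[
c^j_v\zeta'(z_v)\le\min\big\{w_v,\sqrt{w_vb_j/\delta}\,\big\}.
\]
By \eqref{eq:long}, only levels with $b_j<16kw_v$ occur, and those with $b_j<\delta w_v$ form a geometric series. The sum over $j$ is therefore $\O(w_v\log(k/\delta))$. So the first term is $\O(\log k)\sum_vw_vm_v$.

For the second term, define for each active level a vector $f_j$ with entries
\[
f_j(v)=c^j_v\,\zeta'(z_v)\sqrt{z_v/(w_vb_j)} .
\]
For active levels $i\le j$, \eqref{eq:zeta} and $c_v^j\le w_v$ give
\[
0\le f_i\cdot f_j=\sum_v\frac{c_v^ic_v^j\,\zeta(z_v)}{w_v\sqrt{b_ib_j}}
\le\frac{Z_i}{\sqrt{b_ib_j}}\le2^{-(j-i)/2}.
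\]
The Gram matrix of these vectors has row sums at most $1+2/(\sqrt2-1)<6$. Thus $\sum_j(f_j\cdot g)^2\le6|g|^2$ for every vector $g$. The martingale part of $\dd Z_j/\sqrt{b_j}$ is that of $f_j\cdot g$ for $g(v)=\sqrt{w_v/z_v}\,\dd z_v$. Consequently,
\[
\sum_{j\text{ active}}\frac{\dd\qv{Z_j}}{b_j}
\le6\sum_{v:\,z_v>\delta}w_v\frac{\dd\qv{z_v}}{z_v}
\le12\sum_vw_v\frac{\dd\qv{z_v}}{z_v+\delta}.
\]
By \eqref{eq:ito}, the second term of \eqref{eq:twoterms} is $\lesssim L\sum_vw_vm_v$.
\end{proof}

\section{Charging to \OPT}\label{sec:charging}

The value that a global batch retains at its expiry certifies expected cost of the optimum during $I_B$.

\begin{lemma}\label{lem:global}
With $Z_B$ evaluated at expiry, $\E\sum_{B\text{ expired}}\min\{b_{j(B)},Z_B\}\lesssim\log k\cdot\OPT_T$.
\end{lemma}
\begin{proof}
Let a batch $B$ of level $j$ expire at time $t$. As $\zeta$ vanishes on $[0,\delta]$ and $\zeta(z)\le z$,
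\[
\min\{b_j,Z_B\}\le\sum_{v\in U_j}z_v(t)\min\{c_v,b_j/\delta\}.
\]
The expiry and the claims are determined by the input up to time $t$. In expectation we may therefore replace $z_v(t)$ by $\one[O_t\text{ misses }v]$. We bound the resulting sum on each input.

If a move of $O$ during $I_B$ uses edge $v$, we charge $\min\{w_v,b_j/\delta\}$ to this use. By Lemma~\ref{lem:feasible}(b) and \eqref{eq:long}, each use is charged at most twice per level, and only when $b_j<16kw_v$. Its total charge is $\O(w_v\log k)$.

Any other missed node $v$ is missed throughout $I_B$. The requests of $B$ arrive during $I_B$, so $O$ has served none of those in $T_v$. The claims in $T_v$ sum to at most the $\Delta_r$ of these requests. Summing over the highest such nodes gives at most $\Delta(B)$, and Lemma~\ref{lem:feasible}(c) completes the proof.
\end{proof}

The factor $\log n$ appears only for local batches, where it multiplies movement in the original metric.

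\begin{lemma}\label{lem:local}
$\E\sum_{B\text{ expired and local}}2^{j(B)}\lesssim\OPT_T+\log n\cdot\E[\OPT]$.
\end{lemma}
\begin{proof}
Fix the input and an expired local batch $B$ of level $j$. Cut the routes of the servers of $O$ during $I_B$ into maximal pieces that stay within one $j$-cluster. There are $k+N_B$ pieces, where $N_B$ counts the moves between clusters. Join each cluster $x$ to the first point of each of its pieces, at cost at most $\omega_j$ per piece. Add a spanning forest of the moves within pieces. This forest consists of fewer than $n$ moves, each of length at most $2\omega_j\le2^j$ in $M$.

Doubling all edges gives a closed walk from each cluster through all of its points that $O$ visits during $I_B$. A request of $B$ that lies on none of these walks has not been served by $O$. Let $F_B$ be the total length of the moves during $I_B$ whose length lies in $[2^j/(16n),2^j]$. Then
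\[
2^{j-1}\le\sum_x\pi_x\le2\omega_j(k+N_B)+2\Big(\frac{2^j}{16}+F_B\Big)+\Delta(B).
\]
Since $2k\omega_j=2^j/8$, this yields $2^j/4\le2\omega_jN_B+2F_B+\Delta(B)$.

We sum over $B$ using Lemma~\ref{lem:feasible}. A move into $T_x$ is charged $2\omega_j$ at most twice for each level at which $x$ is a cluster. By \eqref{eq:long}, these charges total $\O(w_x)$, so the first terms sum to $\O(\move_T(O))$. Each move appears in $F_B$ for $\O(\log n)$ batches. The last terms sum to at most $\delay(O)$.
\end{proof}

Combining Propositions~\ref{prop:base} and~\ref{prop:cost}, inequality~\eqref{eq:split}, and Lemmas~\ref{lem:shortfall}--\ref{lem:local} gives the guarantee of \PB.

\begin{proposition}\label{prop:PB}
$\E[\PB]\lesssim\log k\cdot\OPT_T+\log n\cdot\E[\OPT]$.
\end{proposition}

\section{Removing the dependence on $n$}\label{sec:light}

In this section $h\le k$ is arbitrary, $T$ has light depth $D$, and $A$ is the base trajectory with $\Lambda=DL$. We prove the following bound.

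\begin{proposition}\label{prop:light}
There is an online algorithm with $\E[\ALG]\lesssim D^3L\cdot\OPT_T$.
\end{proposition}

\subsection{Buffers and phases}

The edges to heavy children partition the nodes into \emph{heavy paths}, each ending in a leaf. The nodes of a heavy path $P$ that $A$ misses form a bottom segment of $P$. If this segment is nonempty, let $v_P$ be its top node.

Each request is passed down through the at most $D+1$ heavy paths between the root and its location. A path $P$ holds the request in its \emph{buffer} if $v_P$ exists and the location lies in $T_{v_P}$. Otherwise $P$ passes it on at once. Buffers ignore whether a request has already been served.

While $v_P$ exists, time is divided into \emph{phases} of $P$. A phase ends when $v_P$ changes or ceases to exist, or when the delay accrued in the buffer during the phase reaches $w_{v_P}$. The whole buffer is then passed on. Let $\mathcal W$ be the sum of $w_{v_P}$ over all phases of all paths. There are finitely many phases, since $A$ moves finitely often and every other end of a phase advances a request. Since delays are unbounded, every request eventually leaves all buffers.

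Events at the same time are ordered as follows. First we perform the round trips defined below, from the old configuration. Then $A$ moves. Finally, from the top down, each path whose phase has ended empties its buffer and then receives the requests passed to it.

\begin{lemma}\label{lem:walks}
All requests can be served online at total cost $\move_T(A)+\O(D)\cdot\mathcal W$.
\end{lemma}
\begin{proof}
Consider a phase $(t_0,t_1]$ of $P$ with $v=v_P$. During the phase, $P$ \emph{issues} closed walks from $\pa(v)$. If $\pa(v)$ is covered, each walk is executed as a round trip, at a cost of at most three times its length. Otherwise $v$ is the top of $P$, and the walk is \emph{handed} to the path containing $\pa(v)$.

We define the walks from the bottom up. During $(t_0,t_1)$, the other heavy paths inside $T_v$ are entirely missed and receive no requests. So at time $t_0$ we can compute the chronological list of walks that they would hand to $P$ if the phase never ended. This prediction is correct before $t_1$.

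Each walk issued by $P$ goes down to the leaf of $P$ and back, which has length at most $4w_v$, and includes some lower walks as detours. There are two occasions for issuing one.
\begin{itemize}
\item Before $t_1$, $P$ is handed a walk that it has not yet included. Then $P$ includes all such walks handed to it now. It also includes the longest prefix of the remaining predicted list that has total length at most $Dw_v$.
\item At $t_1$, $P$ issues a last walk, which includes all walks handed to it at $t_1$.
\end{itemize}

Make the last walk responsible for the buffered requests at the leaf of $P$, and let every walk inherit the responsibilities of its detours. A predicted walk is responsible only for requests that arrived by $t_0$, so it serves them even when it is executed early. No walk is postponed. A request that bypasses the buffer of its last path lies on a covered leaf. Hence every request is served by the time it leaves its last path, and the total delay is at most $\mathcal W$.

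Let $\lambda$ be the total length handed to $P$ during the phase. Between two consecutive walks of the first kind, $P$ is handed a whole prefix and the walk after it, of total length above $Dw_v$. So $P$ issues at most $2+\lambda/(Dw_v)$ walks. Only the last prefix can contain walks that are not handed over before $t_1$. The total length issued is thus at most
\[
\lambda+Dw_v+4w_v\Big(2+\frac{\lambda}{Dw_v}\Big)=\Big(1+\frac4D\Big)\lambda+(D+8)w_v .
\]
Walks are handed up at most $D$ times, so the executed walks have total length at most $e^4(D+8)\mathcal W$.
\end{proof}

\subsection{Charging the phases}

The phases depend on $A$, so Proposition~\ref{prop:base} does not apply to them directly. We compare them with a penalty that is defined by the input alone.

The \emph{stage} of a request $r$ is the lowest ancestor of $p_r$ that has had no tick strictly after $a_r$. A non-root node $v$ \emph{ticks} when the delay accrued since its previous tick by requests of stage $v$ reaches $w_v$. The root never ticks. Again, it is irrelevant whether requests have been served. Every tick raises the stage of some request, so there are finitely many ticks. For a trajectory $Y$, let
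\[
\pen(Y)=\sum_{v\text{ ticks at }t}w_v\one[Y_t\text{ misses }v]
+\sum_r\int_{a_r}^\infty\one[Y_t\text{ misses the stage of }r]\,\dd\delay_r(t).
\]

\begin{lemma}\label{lem:pen}
$\E[\pen(A)]\lesssim\OPT_T$.
\end{lemma}
\begin{proof}
Ticks and stages are determined by the input so far. Proposition~\ref{prop:base} and $\zeta(z)\le z$ give $\E[\pen(A)]\le36\,\E[\pen(O)]$.

Consider the closed interval between consecutive ticks of $v$, or from time $0$ to its first tick. The final tick and the delay of stage $v$ in this interval contribute at most $2w_v$ to $\pen(O)$. If $O$ uses edge $v$ in the interval, we charge this use, and each use is charged at most twice. Otherwise $O$ covers $v$ throughout and contributes nothing, or misses $v$ throughout. In the last case, the requests of stage $v$ arrived within the interval and are not served during it, so $O$ pays their delay $w_v$.

Each unit of delay belongs to one stage, and no request has stage $v$ after the last tick of $v$. Hence $\E[\pen(O)]\le4\,\OPT_T$.
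\end{proof}

\begin{lemma}\label{lem:phases}
$\mathcal W\lesssim D\cdot\move_T(A)+D^2\cdot\pen(A)$.
\end{lemma}
\begin{proof}
A \emph{run} is a maximal sequence of contiguous phases of a path $P$ with the same node $v=v_P$. A run ends only when $A$ crosses edge $v$, or crosses edge $\pa(v)$ with $\pa(v)\in P$. Therefore $\sum_{\text{runs}}w_v\lesssim\move_T(A)$. All phases of a run except the last end because of delay. Cut these into \emph{groups} of $D+2$ consecutive phases. At most $D+2$ phases per run remain, and they account for the first term.

Consider a group spanning $(t_0,t_1]$. We claim that the buffer of $P$ in its last phase holds only requests that arrived after $t_0$. Requests located in $T_v$ are treated alike by the at most $D$ paths above $P$. They never overtake each other on the way to $P$, and those that share a buffer stay together. After the events at $t_0$, the requests still above $P$ thus form at most $D$ bundles. Each of the phases $2,\dots,D+1$ has a nonempty buffer, so each receives a delivery after $t_0$. As long as a bundle remains, each delivery includes one. This proves the claim.

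So requests that are located in $T_v$ and arrive after $t_0$ accrue delay at least $w_v$ before $t_1$. Either $v$ ticks during $(t_0,t_1)$, or all this delay has its stage in $T_v$. As $A$ misses $v$ throughout $(t_0,t_1)$, the nodes of $T_v$ contribute at least $w_v$ to $\pen(A)$ in this interval. Each contribution is used by at most one group on each of at most $D+1$ paths. The groups therefore have total weight at most $(D+2)(D+1)\pen(A)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:light}]
By Lemmas~\ref{lem:walks} and~\ref{lem:phases}, the cost is $\lesssim D^2\move_T(A)+D^3\pen(A)$. Apply Proposition~\ref{prop:base} and Lemma~\ref{lem:pen}.
\end{proof}

\section{Proof of the main theorems}

It remains to choose the tree $T$.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:tree}}]
Let $M$ be the vertex set of the given tree, and scale all costs so that its shortest edge has length $1$. For $i\ge0$, the nodes of $T$ that lie $i$ steps above the leaves are the components formed by the edges of length below $\tau^i$. We stop once a single component remains, and give the leaf edges of $T$ length $D\tau$.

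Suppose the longest edge between two points has length in $[\tau^{i-1},\tau^i)$. Their distance then lies in $[\tau^{i-1},2D\tau^i]$ in $M$ and in $[2D\tau^i,4D\tau^i]$ in $T$. So $T$ is an HST over $M$, and $\OPT_T=\O(D)\,\E[\OPT]$.

Each component has a unique vertex closest to the root of the given tree. Let its heavy child be the child containing that vertex. Along a light edge, the depth of this vertex strictly increases, so $T$ has light depth $D$. Proposition~\ref{prop:light} and Lemma~\ref{lem:minimax} give the ratio $\O(D^4L)$, and $L=\O(\log\frac{2k}{k-h+1})$.
\end{proof}

For weighted paging, take the star in which each edge has half the weight of its page, and cache the last leaf visited by each server. Movement and fetch cost then correspond up to an additive constant.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:metric}}]
If $k\ge n$, we put a server on every point, so let $k<n$. For an ultrametric, rounding distances up to powers of $\tau$ gives an HST over $M$ of constant distortion. Proposition~\ref{prop:PB} and Lemma~\ref{lem:minimax} then yield the ratio $\O(\log n)$.

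By \cite{FRT}, every $n$-point metric has a finitely supported distribution over ultrametrics that never shrink a distance and stretch each distance by $\O(\log n)$ in expectation. Draw one independently of the input and round it to an HST $T$. The average of $\OPT_T$ is $\O(\log n)\,\E[\OPT]$. Proposition~\ref{prop:PB} gives expected cost $\O(\log k\log n)\,\E[\OPT]$ plus a constant that is independent of the input distribution. Lemma~\ref{lem:minimax} completes the proof.
\end{proof}

\section*{Disclosure of AI usage}
This paper, including its proofs, was written by an AI model (Claude). The proofs have not been formally verified.

\appendix

\section{The minimax step}\label{app:minimax}

\begin{proof}[Proof of Lemma~\ref{lem:minimax}]
The \emph{checkpoints} of an input are its arrival times and, for its $i$-th request, the first times at which the delay reaches each multiple of $2^{-i}$. They are known online, and every bounded interval contains finitely many. Postponing all moves of an algorithm to the next checkpoint adds at most $\sum_i2^{-i}\le1$ to its cost.

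At a checkpoint, it suffices to choose a set of points to visit and a final configuration, and to realize this choice as cheaply as possible. Deterministic algorithms of this form make one of finitely many choices per observed history. They therefore form a compact product space $\mathcal A$, and the Radon probability measures on $\mathcal A$ are weak-$*$ compact.

For an input $\sigma$, the cost $C_{\sigma,N}$ incurred up to the $N$-th checkpoint depends on finitely many coordinates of $\mathcal A$. So the constraint $\int C_{\sigma,N}\,\dd\mu\le\rho\,\OPT(\sigma)+c+1$ defines a closed set of measures $\mu$. By the hypothesis and the minimax theorem for finite games, any finitely many of these constraints can be satisfied together. By compactness, one measure satisfies all of them. Letting $N\to\infty$ gives the claimed bound. As delays are unbounded, finite expected cost implies that every request is served almost surely.
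\end{proof}

\begin{remark}\label{rem:deadlines}
For deadlines, the same proof works with arrivals and deadlines as checkpoints. Given a finite distribution, let $g>0$ be smaller than every gap between distinct such times in its support. Replace each deadline $e$ by a delay that is zero until $e$ and reaches twice the diameter of $M$ at $e+g$. This does not increase the optimum. At time $e$, perform all moves that the algorithm for delay would make until $e+g$. Serve any remaining request due at $e$ by a round trip, which its delay pays for. Hence both theorems hold for deadlines.
\end{remark}

\section{The base trajectory}\label{app:base}

We construct a fractional trajectory here and round it in Appendix~\ref{app:round}. The plan is that of \cite{OAI}: convex functions of rank probabilities give compatible lower bounds, a size-dependent parameter creates slack, and a dominant child receives the remainder.

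We work in the auxiliary time of Section~\ref{sec:potential}. For a positive process $b$, let $Q(Y,b)=\E\int\dd\qv Y/b$. By Cauchy--Schwarz, $Q(\sum_iY_i,\sum_ib_i)\le\sum_iQ(Y_i,b_i)$. The processes below are bounded and all denominators are bounded away from zero, so stochastic integrals have mean zero.

\begin{lemma}\label{lem:track}
Let $Y$ and $b$ be bounded continuous semimartingales, with $b$ positive and bounded away from zero. There is a continuous adapted process $R$ of finite variation with $|R-Y|\le b$ and $\|R\|\le\|Y\|+\|b\|+Q(Y,b)+Q(b,b)$.
\end{lemma}
\begin{proof}
Start with $R=Y$, and move $R$ only when an endpoint of $[Y-b,Y+b]$ pushes it (two-sided Skorokhod reflection). Let $e=(Y-R)/b\in[-1,1]$, so that $e\,\dd R=|\dd R|$. It\^o's formula gives
\[
\dd(be^2)=2e\,\dd Y-2|\dd R|-e^2\,\dd b+\frac{\dd\qv Y-2e\,\dd\qv{Y,b}+e^2\,\dd\qv b}{b}.
\]
The last numerator is at most $2\,\dd\qv Y+2\,\dd\qv b$. Since $be^2$ starts at zero and is nonnegative, taking expectations proves the claim.
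\end{proof}

\paragraph{Lower bounds.}
Mix the posterior law of the optimum's configuration, with weight $1-2\delta$, with two laws of weight $\delta$ each: no servers at all, and $h$ servers on one uniformly random leaf. For $1\le i\le h$, let $a_{v,i}$ be the probability that the mixture has fewer than $i$ servers in $T_v$. Then $\delta\le a_{v,i}\le1-\delta/n$ and $a_{v,1}\le z_v+2\delta$. One crossing of edge $v$ changes only one of these $h$ events, so $\sum_i\|a_{v,i}\|\le m_v$. Define
\[
\alpha_v=\sum_i(1-a_{v,i})^2,\quad \beta_v=\sum_i(1-a_{v,i})^3,\quad
G_v=\alpha_v-\beta_v,\quad X_v=\alpha_v+2G_v .
\]
Here $\alpha_v$ and $\beta_v$ are the expected minima of two and three independent copies of the number of servers in $T_v$. Hence they are \emph{superadditive}: the value at a node is at least the sum over its children. For $\kappa\in[2,3]$, the same holds for
\[
F_v(\kappa)=X_v-\kappa G_v=(3-\kappa)\alpha_v+(\kappa-2)\beta_v\in[\beta_v,\alpha_v].
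\]
The summands of $G_v$ and $X_v$ are $\psi(a)=a(1-a)^2$ and $\chi(a)=(1-a)^2(1+2a)$. They satisfy $\chi'^2\le36\psi$ and $\psi'^2\le4\psi/a$. It\^o's formula, Cauchy--Schwarz, and \eqref{eq:ito} therefore give
\begin{equation}\label{eq:ranks}
\|\alpha_v\|+\|X_v\|+\|G_v\|+Q(\alpha_v,\alpha_v)+Q(X_v,G_v)\lesssim m_v,\qquad
Q(G_v,G_v)\lesssim Lm_v .
\end{equation}
By Lemma~\ref{lem:track}, each non-root node has a finite-variation process $S_v\in[\alpha_v,1.1\alpha_v]$ with $\|S_v\|\lesssim m_v$. Call $v$ \emph{large} when $\alpha_v\ge\frac14$. The parent of a large node is large.

\paragraph{Parameters.}
Fix an internal node $v$, and let $u$ range over its children. Let $X,G,S,m$ be the sums of $X_u,G_u,S_u,m_u$. If $\Lambda=DL$, let $x_u$ indicate the heavy child, and put
\[
\varepsilon_u=\frac1{2D},\qquad\theta_u=\gamma=0,\qquad
\kappa_v=2+\frac{\text{number of light edges above }v}{2D}.
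\]
If $\Lambda=\log(4k)$, let $x_u=S_u/S$ and $\lambda_u=\log(2/x_u)$, and put
\[
\varepsilon_u=\frac{\min\{\Lambda,\lambda_u\}}{30\Lambda},\qquad\theta_u=x_u^2,\qquad
\gamma=\frac{1-\max_ux_u}{10\Lambda},\qquad
\kappa_v=2+\frac{\log(k/\alpha_v)}{2\Lambda}.
\]
In both cases $\kappa_v\in[2,\frac52]$ for large $v$. Also $\gamma+\varepsilon_u\le\frac12$, $\gamma\le5\varepsilon_u$, $\sum_u\theta_u\le1$, and $L+1/\varepsilon_u=\O(\Lambda)$. Call $u$ \emph{dominant} if $x_u\ge\frac23$. We claim that
\begin{equation}\label{eq:params}
\gamma\ge\sum_{u\text{ not dominant}}\varepsilon_u\theta_u,\qquad
\kappa_u\ge\kappa_v+\gamma+\varepsilon_u\one[u\text{ not dominant}].
\end{equation}
This is immediate in the first case. In the second case, the first inequality follows from $\varepsilon_u\theta_u\le x_u/(30\Lambda)$. For the other inequality, a dominant child has $\log(\alpha_v/\alpha_u)\ge(1-x_u)/1.1$. Any other child has $\log(\alpha_v/\alpha_u)\ge s:=\log\frac1{1.1x_u}\ge0.3$, and $\gamma+\varepsilon_u\le(3.8+s)/(30\Lambda)\le s/(2\Lambda)$.

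\paragraph{The allocation.}
From the top down, we define continuous finite-variation processes with $y_{\rm root}=h$ and $0\le y_v\le S_v$ elsewhere, such that
\begin{equation}\label{eq:inv}
y_v\ge F_v(\kappa_v)\quad\text{and}\quad y_v\ge\sum_uy_u\qquad\text{whenever $v$ is large.}
\end{equation}
The first inequality holds at the root. Given $y_v$, let
\[
q_u=G_u/G,\qquad H=(X-y_v)_+,\qquad Y_u=X_u-q_uH-\gamma G_u .
\]
Then $\sum_uY_u\le y_v-\gamma G$. If $v$ is large, superadditivity gives $H\le\kappa_vG$. Otherwise all $a_{u,i}$ exceed $\frac12$, so $X\le4G$. Thus $H\le4G$ at all times. Apply Lemma~\ref{lem:track} to obtain
\[
R_u\in[\,Y_u-\varepsilon_uG_u,\ Y_u+\varepsilon_u\theta_uG\,].
\]
Let $V=\min\{S,y_v-\sum_uR_u\}$ and $f(x)=\min\{1,(6x-3)_+\}$. Define $y_u$ as the point of $[0,S_u]$ nearest to $R_u+f(x_u)V$. At most one child has $f(x_u)>0$.

To check \eqref{eq:inv}, let $v$ be large. Then $Y_u\ge F_u(\kappa_v+\gamma)\ge0$ and $R_u\ge F_u(\kappa_v+\gamma+\varepsilon_u)\ge0$. If no child is dominant, \eqref{eq:params} gives $V\ge0$, so $y_u\ge\min\{S_u,R_u\}$. If $u^*$ is dominant, the other children get $\min\{S_u,R_u\}$. Moreover $y_v-\sum_{u\ne u^*}R_u\ge Y_{u^*}$ by \eqref{eq:params}, so $y_{u^*}\ge\min\{S_{u^*},Y_{u^*}\}$. In both cases $\sum_uy_u\le y_v$, and \eqref{eq:params} gives $y_u\ge F_u(\kappa_u)$ for every large child.

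\begin{lemma}\label{lem:localmove}
$\sum_u\|y_u\|\lesssim\|y_v\|+\Lambda m$, with a multiplicative constant independent of $\tau$.
\end{lemma}
\begin{proof}
The parameters $x_u,\varepsilon_u,\theta_u,\gamma$ have finite variation, and
\begin{equation}\label{eq:slow}
\E\int S\sum_u|\dd x_u|\le2\sum_u\|S_u\|\lesssim m .
\end{equation}
When they are not constant, both $G_u$ and $\theta_uG$ are at most $x_uS$. So their changes contribute $\lesssim m$ to the finite-variation parts of all $\varepsilon_uG_u$, $\varepsilon_u\theta_uG$, and $\gamma G_u$ together. Since $|V|=\O(S)$, we also have $\sum_u\|y_u\|\lesssim\|y_v\|+m+\sum_u\|R_u\|$. Now Lemma~\ref{lem:track} and \eqref{eq:ranks} give
\begin{equation}\label{eq:R}
\sum_u\|R_u\|\lesssim Lm+\sum_u\|Y_u\|+\sum_uQ\big(Y_u,\varepsilon_u(q_u+\theta_u)G\big).
\end{equation}
We bound both sums in terms of
\[
J=\sum_u\E\int\frac{G\,\dd\qv{q_u}}{\varepsilon_u(q_u+\theta_u)} .
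\]

Tanaka's formula gives $\dd\qv H\le\dd\qv X$. It also gives $\|H\|\lesssim m+\|y_v\|$, because the increasing local-time term has expectation at most $\sup H+\|X-y_v\|$. Next,
\[
\dd\qv{Y_u}\le4\big(\dd\qv{X_u}+q_u^2\,\dd\qv X+16G^2\,\dd\qv{q_u}+\gamma^2\,\dd\qv{G_u}\big).
\]
Using $\sum_uq_u^2/G_u=1/G$, $Q(X,G)\lesssim m$, and \eqref{eq:ranks}, the last sum in \eqref{eq:R} is $\lesssim\Lambda m+J$.

For the other sum, the product rule gives
\[
\partial(q_uH)=q_u\,\partial H+\frac HG\big(\partial G_u-q_u\,\partial G-\dd\qv{q_u,G}\big)+\dd\qv{q_u,H}.
\]
For $Z\in\{G,H\}$ we have
\[
|\dd\qv{q_u,Z}|\le\frac{G\,\dd\qv{q_u}}{q_u+\theta_u}+(q_u+\theta_u)\frac{\dd\qv Z}G .
\]
As $\sum_u(q_u+\theta_u)\le2$ and $Q(Z,G)\lesssim Lm$, it follows that $\sum_u\|Y_u\|\lesssim\|y_v\|+Lm+J$.

It remains to show $J\lesssim\Lambda m$. Expanding the squares gives
\[
\sum_u\frac{G\,\dd\qv{q_u}}{q_u}=\sum_u\frac{\dd\qv{G_u}}{G_u}-\frac{\dd\qv G}G ,
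\]
whose expected integral is $\lesssim Lm$. This settles the case $\Lambda=DL$. In the other case $1/\varepsilon_u\le30+30\Lambda/\lambda_u$, so it suffices to prove
\begin{equation}\label{eq:cond}
\sum_u\E\int\frac{G\,\dd\qv{q_u}}{\lambda_u(q_u+\theta_u)}\lesssim m .
\end{equation}
Let $g(q,\theta)=(q+\theta)\log(1+q/\theta)-q$, and consider $\Psi_u=G\,g(q_u,\theta_u)/\lambda_u$ as a function of $(G_u,G,x_u)$. Its second-order It\^o term is half the integrand in \eqref{eq:cond}. At $(q_u,\theta_u)$, the partial derivatives of $g$ satisfy
\[
0\le g_q=\log(1+q/\theta)\le2\lambda_u,\qquad
g-qg_q=\theta g_\theta=\theta\log(1+q/\theta)-q\in[-q,0].
\]
Hence $0\le\Psi_u\le2G_u$, and the three partial derivatives of $\Psi_u$ are $\O(1)$, $\O(q_u)$, and $\O(G_u/x_u)=\O(S)$. By \eqref{eq:ranks} and \eqref{eq:slow}, the first-order terms of $\sum_u\Psi_u$ have absolute expectation $\lesssim m$. This proves \eqref{eq:cond}.
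\end{proof}

Let $C$ be the multiplicative constant in Lemma~\ref{lem:localmove}, and fix $\tau=\max\{4,2C\}$. Multiply the lemma by the edge length of the children and sum over $v$. Since $\|y_{\rm root}\|=0$, the terms $\|y_v\|$ on the right total at most half the left side. We obtain
\begin{equation}\label{eq:fracmove}
\sum_vw_v\|y_v\|\lesssim\Lambda\cdot\OPT_T .
\end{equation}

\section{Rounding}\label{app:round}

We apply the rounding map of \cite{BCLLM} and then the balanced rounding of \cite{BBMN}, which is also used in \cite{OAI}.

\begin{proof}[Proof of Proposition~\ref{prop:base}]
Let $\sigma(y)=\lfloor y\rfloor+(2(y-\lfloor y\rfloor)-1)_+$. This map is nondecreasing and $2$-Lipschitz. It satisfies $\sigma(y+y')\ge\sigma(y)+\sigma(y')$, because it is convex on $[0,1]$ with $\sigma(0)=0$ and $\sigma(y+1)=\sigma(y)+1$. Let $\eta=27\delta\le\frac12$, and note that $(1+\eta)h\le k+\frac12$.

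Put $\bar y_{\rm root}=k$ and $\bar y_v=\sigma((1+\eta)y_v)$ elsewhere. If $v$ is large, \eqref{eq:inv} gives $\bar y_v\ge\sum_u\bar y_u$. Otherwise every child has $(1+\eta)y_u\le1.5\cdot1.1/4<\frac12$, so $\bar y_u=0$ and the same inequality holds. Thus $\bar y$ describes $k$ units of mass on the nodes of $T$.

We always have $y_v\ge1-3a_{v,1}$. For large $v$ this follows from $y_v\ge\beta_v$, and otherwise $a_{v,1}>\frac12$. Hence
\begin{equation}\label{eq:miss}
(1-\bar y_v)_+\le2\big(1-(1+\eta)(1-3a_{v,1})\big)_+\le9(z_v-4\delta)_+\le36\,\zeta(z_v).
\end{equation}

Condition on the input and the Brownian motions, and consider $\bar y$ only at real times. We maintain a random configuration whose number $N_v$ of servers in $T_v$ is \emph{balanced}: it has mean $\bar y_v$ and lies in $\{\lfloor\bar y_v\rfloor,\lceil\bar y_v\rceil\}$. Then $v$ is missed with probability $(1-\bar y_v)_+$, which is bounded by \eqref{eq:miss}.

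Suppose $\bar y$ changes to $\bar y'$. We choose the new counts $N'$ from the top down, treating the mass on $v$ itself as one more child. Write $e_v=\E|N_v'-N_v|$, and suppose $N_v'$ has been chosen. Couple each $N_u$ monotonically with a balanced variable $P_u$ of mean $\bar y_u'$, so that $\E|P_u-N_u|=|\bar y_u'-\bar y_u|$. Among all joint laws in which each $N_u'$ is distributed as $P_u$, choose one that minimizes
\[
\E\Big[\sum_u|N_u'-P_u|+2|\Gamma|\Big],\qquad\text{where }\Gamma=\sum_uN_u'-N_v' .
\]

We claim that $\Gamma=0$. Since $\Gamma$ has mean zero, there would otherwise be an outcome with $\Gamma>0$ and one with $\Gamma<0$. The values of $N_v'$ differ by at most one, so some $N_u'$ is larger in the first outcome than in the second. Exchanging this coordinate on equal probability masses preserves the marginals and lowers the objective, a contradiction.

Comparing with the choice $N_u'=P_u$ now gives
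\[
\sum_ue_u\le2e_v+3\sum_u|\bar y_u'-\bar y_u| .
\]
The mass on $v$ itself changes by at most the sum of the changes at $v$ and at its true children. As $e_{\rm root}=0$ and $\tau\ge4$, weighted summation yields $\sum_vw_ve_v=\O(\sum_vw_v|\bar y_v'-\bar y_v|)$. The left side is the expected cost of the transition. The same procedure reaches the first balanced state from the initial configuration at constant cost. Together with \eqref{eq:fracmove}, this proves the movement bound.
\end{proof}

\end{document}
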